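\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\I}{\mathbf I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[The isoperimetric gap and asymptotic dimension]{Gromov's isoperimetric gap conjecture and the asymptotic dimension of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
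We prove Gromov's isoperimetric gap conjecture: a proper cocompact CAT(0) space without $(k+1)$-flats satisfies a linear isoperimetric inequality for integral $k$-cycles. We also prove that every CAT(0) group has finite asymptotic dimension, and in particular is exact. Both results hold for all complete CAT(0) spaces of bounded geometry, with the asymptotic rank in place of the maximal dimension of a flat.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{Hadamard space} is a complete CAT(0) space. It has \emph{bounded geometry} if for all $R,r>0$ the cardinalities of $r$-separated subsets of $R$-balls are uniformly bounded. Examples are all proper cocompact CAT(0) spaces and all Hadamard manifolds with Ricci curvature bounded below. The \emph{asymptotic rank} of a Hadamard space is the supremum of all $m$ such that the Euclidean unit $m$-ball is a Gromov--Hausdorff limit of subsets rescaled by factors tending to $0$. We write $\I_k(X)$ for the integral currents of Ambrosio--Kirchheim \cite{AK}, $\I_{k,c}(X)$ for those with compact support, and $\M$ for mass.

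In a Hadamard space every $k$-cycle $T$ has a filling of mass at most $C_k\M(T)^{1+1/k}$ \cite{Wen05}, and the exponent is optimal if there is a $(k+1)$-flat. Gromov \cite[\S6.B$_2$, p.~128]{Gro} conjectured that a proper cocompact CAT(0) space without such a flat satisfies a linear inequality. We prove this.

\begin{mainthm}\label{A}
Let $k\ge1$. Let $X$ be a proper cocompact CAT(0) space containing no isometric copy of $\R^{k+1}$, or a Hadamard space of bounded geometry and asymptotic rank at most $k$. There is a constant $C$ such that every cycle $T\in\I_k(X)$ bounds some $W\in\I_{k+1}(X)$ with
\[ \M(W)\le C\,\M(T). \]
If $T$ has compact support, then $W$ can be chosen with compact support.
\end{mainthm}

A metric space has \emph{finite asymptotic dimension} \cite{Gro} if there is $n$ such that, for every $r$, it has a uniformly bounded cover in which each set of diameter at most $r$ meets at most $n+1$ members.

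\begin{mainthm}\label{B}
Every Hadamard space of bounded geometry has finite asymptotic dimension. Hence so does every group acting properly and cocompactly by isometries on a proper CAT(0) space.
\end{mainthm}

The second sentence follows from the first by the \v Svarc--Milnor lemma. It applies to the fundamental group of every closed nonpositively curved manifold. By \cite{HR,Oza,Yu}, all CAT(0) groups therefore have Yu's property~A, are exact, and embed coarsely into Hilbert space.

\subsection*{Previous results}
Wenger \cite{Wen11} proved the filling bound $o(\M(T)^{1+1/k})$ at and above the asymptotic rank. Linear inequalities were known for hyperbolic groups \cite{Lan}, symmetric spaces \cite{Leu}, homogeneous Hadamard manifolds \cite{Isl}, and cycles of controlled density \cite{GL}. In rank two, the exponent $1+\delta$ was obtained by Dru\c tu--Lang--Papasoglu--Stadler \cite{DLPS} for surfaces of fixed genus, and by Lang--Stadler--Urech \cite{LSU} for general cycles if the asymptotic Nagata dimension is finite. Peteranderl \cite{Pet} proved the linear inequality in every rank under that same dimension hypothesis, which is not known to hold for cocompact spaces. Stadler \cite{Sta} then constructed proper CAT(0) spaces whose filling function at the asymptotic rank is at least $cv\log v$. So bounded geometry cannot be weakened to properness in Theorem~\ref{A}.

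Finite asymptotic dimension was known for special classes, including finite-dimensional CAT(0) cube complexes \cite{Wri}, buildings \cite{DS}, and proper CAT(0) $3$-manifolds \cite{JL,PS}. For general CAT(0) groups it is recorded as open in \cite{BCGO2}. Even property~A and coarse embeddability are recorded as open in \cite{BCGO1}. Some hypothesis is needed, since Hadamard spaces can contain expanders \cite{Kon}.

We do not prove that the asymptotic \emph{Nagata} dimension is finite. Thus Theorem~\ref{A} is not deduced from Theorem~\ref{B} and \cite{Pet}.

\subsection*{Method}
In Section~\ref{sA} we prove property~A directly. A random walk approaches a target $x$, and by convexity the step taken with $j$ units of distance remaining depends on $x$ with Lipschitz constant $O(1/j)$. These errors are not summable, but their squares are. As in Kakutani's theorem \cite{Kak}, this suffices.

In Section~\ref{sF} we construct, for every $R$, a map of bounded displacement sending every $R$-ball to an almost Euclidean set of dimension at most the rank. The induction on Euclidean factors used there is modelled on the work of Adams--Ballmann \cite{AB}, with property~A in place of amenability.

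Theorem~\ref{A} follows in Section~\ref{sI}. There we use Peteranderl's idea \cite{Pet} of decomposing the filling instead of the cycle and absorbing the error. Theorem~\ref{B} is proved in Sections~\ref{sD} and~\ref{sM}. The last section adapts the general position and greedy selection arguments used for long thin covers of flow spaces \cite{BLR,KR,Bar}.

\section{Preliminaries}

Balls $B(x,r)$ are closed, and $B^m(r)\subset\R^m$ is centred at $0$. The \emph{displacement} of a self-map $f$ is $\sup_x d(x,fx)$. In a Hadamard space, $[x,y]_t$ is the point at fraction $t$ of the geodesic from $x$ to $y$. We use the following facts from \cite[Chapter II.2]{BH}. Projections to closed convex sets are $1$-Lipschitz. The union of all lines parallel to a given line is convex and splits as $\R\times Y$; in a proper space it is closed. Moreover,
\begin{gather}
d([x,y]_t,[x',y']_t)\le(1-t)d(x,x')+t\,d(y,y'),\label{conv}\\
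d(z,[x,y]_t)^2\le(1-t)d(z,x)^2+t\,d(z,y)^2-t(1-t)d(x,y)^2.\label{cn}
\end{gather}
Every $L$-Lipschitz map from a subset of $\R^m$ to a Hadamard space has an $L$-Lipschitz extension to $\R^m$ \cite{LS}.

A finitely supported probability measure $\alpha$ has a barycentre $\bary\alpha$, the unique minimizer of $z\mapsto\int d(z,\cdot)^2d\alpha$. We denote the minimum by $\Var\alpha$. By \cite[Proposition 4.4, Theorem 6.3]{Stu},
\begin{equation}\label{var}
\int d(z,\cdot)^2\,d\alpha\ge d(z,\bary\alpha)^2+\Var\alpha,
\end{equation}
and $\bary$ is $1$-Lipschitz for the $L^1$-Wasserstein distance. In particular, for probability vectors $s,t$,
\begin{align}
d\Big(\bary\sum s_i\delta_{x_i},\bary\sum s_i\delta_{y_i}\Big)&\le\sum s_i\,d(x_i,y_i),\label{b1}\\
d\Big(\bary\sum s_i\delta_{x_i},\bary\sum t_i\delta_{x_i}\Big)&\le D\|s-t\|_1\quad\text{if all $x_i$ lie in a $D$-ball.}\label{b2}
\end{align}

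\begin{lemma}\label{euc}
For all $m,R,\eps>0$ there is $\eta>0$ with the following property. If $(p_s)$ and $(q_s)$ are families in $\R^m$ of diameter at most $R$, and $\big||p_s-p_t|-|q_s-q_t|\big|\le\eta$ for all $s,t$, then some isometry $g$ of $\R^m$ satisfies $|gp_s-q_s|\le\eps$ for all $s$.
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $\eta\to0$, translated into $B^m(R)$. A Hausdorff sublimit of the sets $\{(p_s,q_s)\}$ is the graph of an isometry between subsets of $\R^m$. It extends to an isometry of $\R^m$, a contradiction.
\end{proof}

\emph{From now on $X$ is a fixed Hadamard space of bounded geometry.} Let $\cX$ be the class of nonempty Hadamard spaces all of whose finite subsets embed in $X$ with arbitrarily small additive error. The members of $\cX$ have bounded geometry with uniform bounds, and so are proper. The class is closed under taking closed convex subsets and pointed Gromov--Hausdorff limits. Every pointed sequence in $\cX$ subconverges, by Gromov's compactness theorem.

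Let $\nu$ be the largest $m$ with $\R^m\in\cX$. It is finite, since $B^m(1)$ contains a $1$-separated set of $2m$ points. By embedding finite $1$-dense subsets of large Euclidean balls, we see that $\nu$ is at most the asymptotic rank. If $X$ is cocompact, translating such embeddings and passing to a diagonal limit over finite subsets of $\mathbb Q^\nu$ produces a $\nu$-flat in $X$. So under either hypothesis of Theorem~\ref{A} we have $k\ge\nu$.

In each $Z\in\cX$ fix a maximal $1$-separated set $V$. Let $N$, depending only on $X$, bound the number of points of $V$ in any $2$-ball. Put $h_v(x)=\max\{0,2-d(x,v)\}$ and $\xi(x)=h(x)/\|h(x)\|_2\in\ell^2(V)$. Since $\|h(x)\|_2\ge1$, we have
\begin{equation}\label{xi}
\|\xi(x)\|_2=1,\qquad \spt\xi(x)\subset B(x,2),\qquad\|\xi(x)-\xi(y)\|_2\le\sqrt{2N}\,d(x,y).
\end{equation}
We also use $\|p-q\|_1\le2\|\sqrt p-\sqrt q\|_2$ for probability vectors $p,q$, which follows from Cauchy--Schwarz.

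\section{Property A}\label{sA}

\begin{theorem}\label{propA}
For every $Z\in\cX$ and every integer $R\ge2$ there are probability measures $\mu_x$ on $V\cap B(x,R)$, $x\in Z$, with
\[\|\mu_x-\mu_y\|_1\le9\sqrt{N/R}\;d(x,y).\]
\end{theorem}
\begin{proof}
For $x\in Z$ and an integer $j\ge3$, define a Markov kernel on $V$ by
\[P^x_j(u,v)=\xi_v\big([u,x]_{3/j}\big)^2.\]
If $d(u,x)\le j$ and $P_j^x(u,v)>0$, then $d(v,x)\le(1-3/j)j+2=j-1$.

Fix $o\in V$. For $n>R$ let $\mathbb P^n_x$ be the law of the chain $v_n=o,v_{n-1},\dots,v_R$ in which $v_{j-1}$ has conditional law $P^x_j(v_j,\cdot)$. Let $\mu^n_x$ be the law of $v_R$. For $n\ge d(o,x)$ it is supported in $B(x,R)$.

By \eqref{conv} and \eqref{xi}, for every $u\in V$,
\[
\sum_v\sqrt{P^x_j(u,v)P^y_j(u,v)}=1-\tfrac12\big\|\xi([u,x]_{3/j})-\xi([u,y]_{3/j})\big\|_2^2\ge1-a_j,
\]
where $a_j=\min\{1,9Nd(x,y)^2/j^2\}$. Summing over $v_R$ first, then over $v_{R+1}$, and so on, gives
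\[
\sum_{\text{paths }\omega}\sqrt{\mathbb P^n_x(\omega)\mathbb P^n_y(\omega)}\ge\prod_{j=R+1}^n(1-a_j)\ge1-\frac{9Nd(x,y)^2}{R}.
\]
Hence $\|\mu_x^n-\mu_y^n\|_1\le\|\mathbb P_x^n-\mathbb P_y^n\|_1\le2\sqrt{18N/R}\,d(x,y)$. Since $V\cap B(x,R)$ is finite, we can define $\mu_x$ as the limit of $\mu_x^n$ along a fixed nonprincipal ultrafilter.
\end{proof}

\section{Flattening}\label{sF}

A map $f$ is \emph{$\eta$-short} if $d(fx,fy)\le(1+\eta)d(x,y)+\eta$ for all $x,y$. It need not be continuous. For $\delta\le1$, a composition of three $\delta$-short maps is $7\delta$-short. A subset $A$ of $Z\in\cX$ is \emph{$\eta$-flat} if there is an $\eta$-short map $\pi\colon Z\to\R^\nu$ with
\[|\pi a-\pi b|\ge d(a,b)-\eta\qquad(a,b\in A).\]

\begin{theorem}\label{flat}
For all $R\ge1$ and $\eta\in(0,1]$ there is an $\eta$-short map $f\colon X\to X$ of bounded displacement that sends every set of diameter at most $R$ to an $\eta$-flat set.
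\end{theorem}

Let $\cX_m$ consist of the members of $\cX$ that split as $\R^m\times Y$. We prove the following statement by downward induction on $m$.
\begin{itemize}
\item[$(F_m)$] For all $R\ge1$ and $\eta\in(0,1]$ there is $D$ such that every $Z\in\cX_m$ has an $\eta$-short self-map of displacement at most $D$ sending sets of diameter at most $R$ to $\eta$-flat sets.
\end{itemize}
The statement $(F_{\nu+1})$ is vacuous, and $(F_0)$ implies the theorem. Fix $m\le\nu$ and assume $(F_{m+1})$.

For $Z=\R^m\times Y\in\cX_m$ choose $p\in Y$, and let $H$ be the distance function from $\R^m\times\{p\}$. Let $\Phi_t\colon Z\to Z$ move the $Y$-coordinate a distance $t$ towards $p$, stopping if it reaches $p$. This map is $1$-Lipschitz. Indeed, triangle comparison reduces the claim to $Y=\R^2$ and $p=0$, where the map is the identity minus the projection to $B^2(t)$.

\begin{lemma}\label{split}
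Let $\rho,\delta>0$, and let $t$ be large enough in terms of $\rho,\delta$. For every $Z\in\cX_m$ and $z\in Z$ with $H(z)\ge2t$, there are $Z'\in\cX_{m+1}$ and $\delta$-short maps $\phi\colon Z\to Z'$ and $\psi\colon Z'\to Z$ such that $d(\psi\phi x,\Phi_tx)\le\delta$ on $B(z,\rho)$.
\end{lemma}
\begin{proof}
Suppose that $(Z_n,z_n,t_n)$ are counterexamples with $t_n\to\infty$. After passing to a subsequence, we have pointed limits
\[(Z_n,z_n)\to(Z_\infty,z_\infty),\qquad(Z_n,\Phi_{t_n}z_n)\to(\R^m\times Y_\infty,o),\]
and the maps $\Phi_{t_n}$ converge to a $1$-Lipschitz map $\Phi$ with $\Phi z_\infty=o$. Thus there are maps $i_n\colon B(z_n,\rho)\to B(z_\infty,\rho)$ and $j_n\colon B(o,\rho)\to Z_n$, with additive distortion tending to $0$, such that $d(j_n\Phi i_nx,\Phi_{t_n}x)\to0$ uniformly.

For $x_n\in B(z_n,\rho)$, the curve $s\mapsto\Phi_{t_n+s}x_n$, $|s|\le t_n-\rho$, is a unit speed geodesic with constant $\R^m$-coordinate. It stays within $\rho$ of the corresponding curve for $z_n$. We may assume that the $Y$-components of the latter curves converge to a line $\ell\subset Y_\infty$. By Arzel\`a--Ascoli, $\Phi(B(z_\infty,\rho))$ lies in $Z'=\R^m\times P$, where $P$ is the union of the lines parallel to $\ell$. Since $P$ is closed, convex and splits off a line, $Z'\in\cX_{m+1}$.

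Precompose $\Phi i_n$ and $j_n$ with the projections to $B(z_n,\rho)$ and $B(o,\rho)$, respectively. For large $n$ this gives the required $\phi$ and $\psi$, a contradiction.
\end{proof}

In the next lemma it is essential that $\kappa$ does not depend on $\eps$.

\begin{lemma}\label{glue}
For $R\ge1$ and $\eta\in(0,1]$ there is $\kappa\in(0,1)$ with the following property. For every $\eps>0$ there is $D$ such that each $Z\in\cX_m$ has an $\eps$-short self-map $g$ of displacement at most $D$ satisfying:
\begin{itemize}
\item[$(*)$] if $\diam A\le R$ and $d(ga,gb)\ge d(a,b)-\kappa$ for all $a,b\in A$, then $A$ is $\eta$-flat.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $Q$ such that every set of diameter at most $R$ in a member of $\cX$ has an $\eta/20$-dense subset with at most $Q$ points. Put $\kappa=\eta/(20Q^2)$. Let $\delta\in(0,1)$ be small in terms of $R,\eta,\kappa,\eps$.

Let $D_1$ be the constant of $(F_{m+1})$ for the parameters $(2R+1,\delta)$, and put $D_2=2D_1+2$. Theorem~\ref{propA} gives $\rho$ and probability measures $\mu_x$ on $V\cap B(x,\rho)$ with
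\[\|\mu_x-\mu_y\|_1\le(\delta/D_2)\,d(x,y).\]
Choose $t\ge\rho+R+D_2$ to which Lemma~\ref{split} applies with the parameters $(\rho+R,\delta)$. None of these constants depends on $Z$.

Call $v\in V$ \emph{far} if $H(v)\ge2t$. For far $v$, take $\phi_v,\psi_v,Z'_v$ from Lemma~\ref{split}, take $f_v\colon Z'_v\to Z'_v$ from $(F_{m+1})$, and put $g_v=\psi_vf_v\phi_v$. For all other $v$ put $g_v=\Phi_t$. Each $g_v$ is $7\delta$-short, and $d(g_vx,\Phi_tx)\le D_2$ on $B(v,\rho+R)$. Define
\[\bar g(x)=\bary\sum_v\mu_x(v)\,\delta_{g_v(x)},\qquad g=\Phi_{3t}\circ\bar g.\]
Then $d(\bar gx,\Phi_tx)\le D_2$, so $g$ has displacement at most $4t+D_2$.

Let $x,a,b$ have mutual distances at most $R$. Use \eqref{b2} to replace the weights $\mu_a$ and $\mu_b$ by $\mu_x$, and then apply \eqref{b1}. This gives
\begin{equation}\label{avg}
d(ga,gb)\le\sum_v\mu_x(v)\,d(g_va,g_vb)+\delta\big(d(x,a)+d(x,b)\big).
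\end{equation}
Taking $x=a$ and subdividing geodesics into pieces of length at most $1$, we see that $g$ is $15\delta$-short, hence $\eps$-short.

Let $A$ satisfy the hypothesis of $(*)$, and fix $x\in A$. Suppose first that some $v\in\spt\mu_x$ is not far. Then $H\le2t+\rho+R+D_2\le3t$ on $\bar g(A)$, so $g(A)\subset\R^m\times\{p\}$. Since $m\le\nu$, the $\R^m$-component of $g$ shows that $A$ is $\eta$-flat.

Now suppose that all $v\in\spt\mu_x$ are far. Let $A_0\subset A$ be $\eta/20$-dense with $|A_0|\le Q$. For $a,b\in A_0$ the numbers
\[d(a,b)+14\delta R-d(g_va,g_vb)\]
are nonnegative. By \eqref{avg}, their $\mu_x$-mean is at most $\kappa+16\delta R\le2\kappa$. Summing over pairs, we find a single far $v$ with
\[d(g_va,g_vb)\ge d(a,b)-2Q^2\kappa=d(a,b)-\eta/10\qquad(a,b\in A_0).\]
Since $\diam\phi_v(A)\le2R+1$, the set $f_v\phi_v(A)$ is $\delta$-flat, say by means of $\pi'$. The map $\pi=\pi'f_v\phi_v$ is $7\delta$-short. As $\psi_v$ is $\delta$-short and $\delta$ is small, the last display gives $|\pi a-\pi b|\ge d(a,b)-\eta/5$ on $A_0$. By density of $A_0$, we get $|\pi a-\pi b|\ge d(a,b)-\eta$ on $A$.
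\end{proof}

\begin{proof}[Proof of $(F_m)$]
We use an approximate version of Browder's fixed point scheme \cite{Bro}. Take $\kappa$ from Lemma~\ref{glue} for $(2R+1,\eta)$, and put $\lambda=\kappa/(2R)$. Let $\eps\le\lambda/2$ be small in terms of $\lambda$ and $\eta$, and take the corresponding $g$ and $D$.

For $x\in Z$, the map $G_x(u)=[gu,x]_\lambda$ satisfies
\[d(G_xu,G_xu')\le(1-\lambda/2)\,d(u,u')+\eps.\]
By iterating $G_x$ we find a point $f(x)$ that it moves by at most $\zeta=3\eps/\lambda$. For $u=fx$ and $w=fy$, inequality \eqref{conv} gives
\begin{equation}\label{res}
d(u,w)\le(1-\lambda)\,d(gu,gw)+\lambda\,d(x,y)+2\zeta.
\end{equation}
Hence $(\lambda-\eps)d(u,w)\le\lambda d(x,y)+\eps+2\zeta$. For small $\eps$, the map $f$ is therefore $\eta$-short, and $2\zeta\le\kappa/2$. Also $d(u,x)\le\zeta+(1-\lambda)(D+d(u,x))$, so $f$ has displacement at most $(D+\zeta)/\lambda$.

If $\diam A\le R$, then $\diam f(A)\le2R+1$, and \eqref{res} gives $d(gu,gw)\ge d(u,w)-\kappa$ on $f(A)$. By $(*)$, the set $f(A)$ is $\eta$-flat. This completes the induction and proves Theorem~\ref{flat}.
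\end{proof}

\section{Proof of Theorem~\ref{A}}\label{sI}

For a cycle $T\in\I_{k,c}(X)$, let $\Fill(T)$ be the infimal mass of its compactly supported fillings. If $h\colon X\to X$ is $L$-Lipschitz with $L\ge1$, the geodesic homotopy gives
\begin{equation}\label{hom}
\Fill(T-h_\#T)\le(k+1)L^k\sup_{x\in\spt T}d(x,hx)\;\M(T);
\end{equation}
see \cite[\S3.3]{BWY} or \cite[\S2.2]{Pet}. Taking $h$ constant shows that $\Fill(T)<\infty$.

\begin{lemma}\label{cut}
For every $\eps>0$ there is $R\ge1$ such that each $W\in\I_{k+1,c}(X)$ is a finite sum of currents $W^c\in\I_{k+1,c}(X)$ with
\[\diam\spt W^c\le R,\qquad\sum_c\M(\partial W^c)\le2\M(\partial W)+\eps\M(W).\]
\end{lemma}
\begin{proof}
Choose a finite set $U\subset V$ whose unit balls cover $\spt W$. For each $u\in U$ in turn, split off from what remains of $W$ its restriction $W_u$ to a ball $B(u,r_u)$. By the slicing theorem \cite[Theorems 5.6, 5.7]{AK}, we can choose $r_u\in(1,2)$ so that $W_u$ is integral and the slice has mass at most $\|W\|(B(u,2))$. Each cut adds at most twice this amount to the total boundary mass. Therefore
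\[W=\sum_uW_u,\qquad\sum_u\M(\partial W_u)\le\M(\partial W)+2N\M(W).\]

Given $\delta>0$, Theorem~\ref{propA} provides $\rho$ and measures $\mu_u$ on $V\cap B(u,\rho)$ with $\|\mu_u-\mu_{u'}\|_1\le\delta d(u,u')$. We sample them simultaneously as in \cite{KT}. Let $V_0$ be a finite set containing $\spt\mu_u$ for all $u\in U$. Draw independent uniform points $(v_l,s_l)\in V_0\times[0,1]$, $l\ge1$, and put $c(u)=v_l$ for the first $l$ with $s_l<\mu_u(v_l)$. If the first point accepted by $u$ or $u'$ is accepted by both, then $c(u)=c(u')$. Hence
\[\mathbb P\big(c(u)\ne c(u')\big)\le\|\mu_u-\mu_{u'}\|_1.\]

Put $W^c=\sum_{c(u)=c}W_u$, which is supported in $B(c,\rho+2)$. Call $x$ \emph{bad} if the label is not constant on $U\cap B(x,2)$. Each $x$ is bad with probability at most $4N\delta$. Near a point that is not bad, at most one $W^c$ is nonzero, so $\sum_c\|\partial W^c\|=\|\partial W\|$ there. On the bad set we use $\sum_c\|\partial W^c\|\le\sum_u\|\partial W_u\|$. Thus
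\[\mathbb E\sum_c\M(\partial W^c)\le\M(\partial W)+4N\delta\big(\M(\partial W)+2N\M(W)\big).\]
Choose $\delta$ small, and take an outcome that does not exceed the expectation.
\end{proof}

\begin{lemma}\label{local}
Let $k\ge\max\{\nu,1\}$. There is $C_0\ge1$ such that for every $R\ge1$ there is a $C_0$-Lipschitz map $F\colon X\to X$ of bounded displacement with
\[\Fill(F_\#T)\le C_0\M(T)\]
for all cycles $T\in\I_{k,c}(X)$ with $\diam\spt T\le R$.
\end{lemma}
\begin{proof}
Take $f$ from Theorem~\ref{flat} with $\eta=1$, and put $F(x)=\bary\sum_v\xi_v(x)^2\delta_{f(v)}$. Then $d(Fx,fx)\le5$. If $d(x,y)\le1$, all atoms defining $Fx$ and $Fy$ lie in $B(fx,7)$. By \eqref{b2} and \eqref{xi}, the map $F$ is $14\sqrt{2N}$-Lipschitz.

The set $f(\spt T)$ is $1$-flat, say by means of $\pi$. On a maximal $2$-separated subset $A$ of it we have
\[\tfrac12d(a,b)\le|\pi a-\pi b|\le3d(a,b).\]
Extend $\pi|_A$ coordinatewise to a $3\sqrt\nu$-Lipschitz map $p\colon X\to\R^\nu$. Extend $(\pi|_A)^{-1}$ to a $2$-Lipschitz map $s\colon\R^\nu\to X$. The map $h=s\circ p$ is $6\sqrt\nu$-Lipschitz and fixes $A$. Since $F(\spt T)$ lies within distance $7$ of $A$, its points are moved by at most $7(1+6\sqrt\nu)$.

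A compactly supported integral $k$-cycle in $\R^\nu$ vanishes; for $k=\nu$ this is the constancy theorem. So $h_\#F_\#T=0$. Now \eqref{hom}, applied to $F_\#T$, gives the claim with a constant independent of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Apply Lemma~\ref{cut} with $\eps=1/(2C_0)$ to get $R$, and then Lemma~\ref{local} to get $F$, with displacement $D$. Let $T=\partial W$ with $W\in\I_{k+1,c}(X)$. Then
\begin{align*}
\Fill(T)&\le\Fill(T-F_\#T)+\sum_c\Fill(F_\#\partial W^c)\\
&\le\big((k+1)C_0^kD+2C_0\big)\M(T)+\tfrac12\M(W).
\end{align*}
Take the infimum over $W$ and absorb $\frac12\Fill(T)$. This proves the theorem for compactly supported cycles.

Now let $T\in\I_k(X)$ be any nonzero cycle, and let $0<\eps<1$. By slicing, there is a ball $B$ such that $T\llcorner B$ is integral, $\|T\|(X\setminus B)<\eps$, and $\M(\partial(T\llcorner B))<\eps$. If $k=1$, this boundary is zero. If $k\ge2$, it has a filling of mass at most $C_{k-1}\eps^{k/(k-1)}$ in the compact Hadamard space $B$, by \cite{Wen05}. So $T$ is a limit in mass of compactly supported cycles. We can therefore write $T=\sum_jT_j$, with compactly supported cycles $T_j$ and $\sum_j\M(T_j)\le2\M(T)$. The series of their linear fillings converges in mass, as does the series of boundaries. Its sum is the required integral filling.
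\end{proof}

\section{From points to flat discs}\label{sD}

We turn to Theorem~\ref{B}. If $\nu=0$, then $X$ is bounded, so we assume $\nu\ge1$. An \emph{$(m,S)$-disc} is a Borel map $\sigma\colon B^m(S)\to X$ such that, for all $w,w'$ and $t\in[0,1]$,
\begin{equation}\label{disc}
\big|d(\sigma w,\sigma w')-|w-w'|\big|\le1,\qquad d\big(\sigma((1-t)w+tw'),[\sigma w,\sigma w']_t\big)\le1.
\end{equation}
For $a<S$, an $(m,S)$-disc $\tau$ is an \emph{$a$-neighbour} of $\sigma$ if there are $O\in\mathrm O(m)$ and $e\in B^m(a)$ with
\[d\big(\tau(w),\sigma(Ow+e)\big)\le1\qquad(|w|\le S-a).\]

\begin{proposition}\label{P1}
For every $r\ge1$ there is $a\ge1$ such that the following holds for all $S>a$. There are a partition of $X$ into at most $(\nu+1)^2$ classes, an integer $m\le\nu$ for each class, and an $(m,S)$-disc $\sigma_x$ for each $x$ in that class, such that
\begin{enumerate}
\item $\sup_xd(x,\sigma_x(0))<\infty$;
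\item $\sigma_y$ is an $a$-neighbour of $\sigma_x$ whenever $x,y$ are in the same class and $d(x,y)\le r$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P2}
There is $n_*$, depending only on $X$, with the following property. For all $m\le\nu$, all $a\ge1$, and all sufficiently large $S$, there is a map $\chi$ from the set of $(m,S)$-discs to $V$ such that $d(\chi(\sigma),\sigma(0))\le a+8$, and $\chi$ takes at most $n_*$ values on the $a$-neighbours of any disc.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{B}]
Given $r$, take $a$ from Proposition~\ref{P1}. Then take $S$ large enough for Proposition~\ref{P2} for all $m\le\nu$. The fibres of the map
\[x\mapsto(\text{class of }x,\ \chi(\sigma_x))\]
are uniformly bounded. A set of diameter at most $r$ meets at most $(\nu+1)^2n_*$ of them.
\end{proof}

We prove Proposition~\ref{P1} here and Proposition~\ref{P2} in the next section. First we show that flatness passes to barycentres.

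\begin{lemma}\label{hull}
Let $A\subset X$ have diameter at most $R$ and be $\eta$-flat by means of $\pi$. For finitely supported probability measures $\alpha,\alpha'$ on $A$,
\[d(\bary\alpha,\bary\alpha')=\Big|\int\pi\,d\alpha-\int\pi\,d\alpha'\Big|+o(1),\]
where the error tends to $0$ uniformly as $\eta\to0$ with $R$ fixed.
\end{lemma}
\begin{proof}
Let $p,p'$ be the barycentres, and let $z,z'$ be the two integrals. Applying \eqref{var} twice gives
\begin{align*}
d(p,p')^2+\Var\alpha+\Var\alpha'&\le\iint d^2\,d\alpha\,d\alpha'\\
&\le|z-z'|^2+\Var\pi_*\alpha+\Var\pi_*\alpha'+o(1).
\end{align*}
Since $\pi$ is $\eta$-short,
\[\Var\alpha\ge\int|\pi p-\pi(\cdot)|^2d\alpha-o(1)=|\pi p-z|^2+\Var\pi_*\alpha-o(1),\]
and likewise for $\alpha'$. Hence
\[d(p,p')^2+|\pi p-z|^2+|\pi p'-z'|^2\le|z-z'|^2+o(1).\]
This is the upper bound. The case $\alpha'=\alpha$ gives $|\pi p-z|=o(1)$, and similarly $|\pi p'-z'|=o(1)$. The lower bound follows because $\pi$ is $\eta$-short.
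\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
In this proof $C$ denotes constants depending only on $\nu$, and $\beta=1/100$. We choose $G$ large in terms of $S$, and then $\eps\in(0,1/4)$ small in terms of $G$. We put $\rho=r/\eps$. Finally we choose $\eta\in(0,\beta)$ small in terms of all of these.

\emph{Step 1: affine charts.} Let $\cM_x$ be the convex set of finitely supported probability measures $\alpha$ on $X$ with $\int d(x,\cdot)^2d\alpha\le\rho^2$. Define $\cM_x^+$ in the same way with $2\rho$ in place of $\rho$. We claim that there are a $1$-short map $f$ of bounded displacement and affine maps $\ell_x\colon\cM_x^+\to\R^\nu$ such that $b(\alpha)=\bary f_*\alpha$ satisfies
\begin{equation}\label{chart}
\big|d(b\alpha,b\alpha')-|\ell_x\alpha-\ell_x\alpha'|\big|\le\eta\qquad(\alpha,\alpha'\in\cM_x^+).
\end{equation}
Put $R=48\rho^2/\eta$, and take $f$ from Theorem~\ref{flat} for $(2R,\eta')$. Let $\pi_x$ witness the $\eta'$-flatness of $f(B(x,R))$. Let $q_x$ fix $B(x,R)$ pointwise and send its complement to $x$. By \eqref{b1}, for $\alpha\in\cM_x^+$,
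\[d\big(b\alpha,b(q_{x*}\alpha)\big)\le\int_{d(x,\cdot)>R}3d(x,\cdot)\,d\alpha\le12\rho^2/R=\eta/4.\]
So Lemma~\ref{hull} gives \eqref{chart} for $\ell_x\alpha=\int\pi_xfq_x\,d\alpha$, if $\eta'$ is small enough.

For $\alpha\in\cM_x^+$ we have $d(b\alpha,fx)\le4\rho+1$. Hence $\diam\ell_x(\cM_x^+)\le C\rho$. Inserting \eqref{chart} into \eqref{cn} gives
\begin{equation}\label{aff}
d\big(b((1-t)\alpha+t\alpha'),[b\alpha,b\alpha']_t\big)\le\sqrt{C\rho\eta}\le\beta\qquad(\alpha,\alpha'\in\cM_x).
\end{equation}

\emph{Step 2: slowly varying convex bodies.} Let $K_x$ be the closure of $\ell_x(\cM_x)+B^\nu(\beta)$. Let $c_x$ be its centroid, and put $\Delta_x=K_x-K_x$.

Suppose that $d(x,y)\le r$. Then $\cM_x\cup\cM_y\subset\cM_x^+\cap\cM_y^+$. By \eqref{chart} and Lemma~\ref{euc}, after composing $\ell_y$ with an isometry of $\R^\nu$ we have
\[|\ell_x-\ell_y|\le\eps\beta\quad\text{on }\cM_x\cup\cM_y.\]
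Whenever we compare $x$ with $y$, we move all Euclidean objects attached to $y$ by this isometry.

Put $\lambda=(1+\eps)^{-2}$. If $\alpha\in\cM_y$, then $\int d(x,\cdot)^2d\alpha\le(\rho+r)^2=\rho^2/\lambda$, so $\lambda\alpha+(1-\lambda)\delta_x\in\cM_x$. As $\lambda(1+\eps)\beta\le\beta$, the homothety $h$ with centre $\ell_x\delta_x$ and ratio $\lambda$ maps $K_y$ into $K_x$. Symmetrically, a homothety of ratio $\lambda$ maps $K_x$ into $K_y$.

Thus $K=h^{-1}(K_x)$ contains $K_x$ and $K_y$, and each of them fills at least the fraction $\lambda^{2\nu}\ge1-C\eps$ of its volume. Removing a fraction $s$ of the volume of $K$ moves the centroid by a vector in $s(K-K)$. Consequently
\begin{equation}\label{slow}
\Delta_y\subset2\Delta_x,\qquad c_y-c_x\in C\eps\Delta_x.
\end{equation}
In particular $|c_y-c_x|\le C\eps\rho=Cr$. We define $a$ to be this last bound, with $C\ge1$. It does not depend on $S$.

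\emph{Step 3: long directions.} We use two classical facts on convex bodies \cite{Sch}. By John's theorem there is a centred ellipsoid $E_x$ with $E_x\subset\Delta_x\subset\sqrt\nu E_x$. Minkowski's inclusion $-(K_x-c_x)\subset\nu(K_x-c_x)$ gives $c_x+\Delta_x/(\nu+1)\subset K_x$.

Choose $j=j(x)\in\{0,\dots,\nu\}$ such that no semiaxis of $E_x$ has length in $(G^j,G^{j+1}]$. Let $U_x$ be the span of the semiaxes longer than $G^{j+1}$, and let $m(x)=\dim U_x$. The classes are the level sets of $(j,m)$. We have
\begin{equation}\label{gap}
U_x\cap B^\nu(G^{j+1})\subset\Delta_x\subset U_x+B^\nu(\sqrt\nu\,G^j).
\end{equation}
Identify $U_x$ isometrically with $\R^m$. For $G\ge(\nu+1)S$ we have $c_x+w\in K_x$ whenever $w\in U_x$ and $|w|\le S$. Choose $\alpha_{x,w}\in\cM_x$ with
\[|\ell_x\alpha_{x,w}-c_x-w|\le2\beta.\]
By compactness, this choice can be constant on the members of a finite Borel partition of $B^m(S)$. Put $\sigma_x(w)=b(\alpha_{x,w})$. By \eqref{chart} and \eqref{aff}, this is an $(m,S)$-disc. Since $d(\sigma_x(0),fx)\le4\rho+1$, assertion (1) holds.

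Let $x,y$ be in the same class, with $d(x,y)\le r$. By \eqref{slow} and \eqref{gap}, every unit vector of $U_y$ lies within $2\sqrt\nu/G$ of $U_x$. For large $G$ there is therefore a linear isometry $O\colon U_y\to U_x$ with $|Ow-w|\le\beta$ for $|w|\le S$. Let $e$ be the orthogonal projection of $c_y-c_x$ to $U_x$. Then $|e|\le a$, and \eqref{slow} and \eqref{gap} give $|c_y-c_x-e|\le C\eps G^\nu\le\beta$. For $|w|\le S-a$ it follows that
\[|\ell_x\alpha_{y,w}-\ell_x\alpha_{x,Ow+e}|\le7\beta.\]
By \eqref{chart}, $d(\sigma_y(w),\sigma_x(Ow+e))\le1$. This proves (2).
\end{proof}

\section{Partitioning the space of discs}\label{sM}

We prove Proposition~\ref{P2}. For $m=0$, let $\chi(\sigma)$ be a point of $V$ nearest to $\sigma(0)$. Now fix $m\ge1$. Let $\Omega$ be the set of $(m,S)$-discs, and for $u\in V$ put
\[\Omega(u,W)=\{\sigma\in\Omega:d(u,\sigma(0))\le W\},\qquad\Omega_u=\Omega(u,1).\]
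The sets $\Omega_u$ cover $\Omega$. \emph{All constants in this section are independent of $S$ and $u$, and all statements are made for $S$ sufficiently large in terms of these constants.}

We will select a sparse set of markers along each disc by a local rule. The rule depends on finitely many tests of the direction of the disc. General position will ensure that only a bounded number of tests can change their outcome among the neighbours of a given disc.

\subsection{Directions}
For discs $\sigma,\tau$ and affine maps $A,A'$, the function $F(w)=d(\sigma(Aw),\tau(A'w))$ satisfies
\begin{equation}\label{qc}
F((1-t)w+tw')\le(1-t)F(w)+tF(w')+2
\end{equation}
on its domain, by \eqref{conv} and \eqref{disc}. Define
\[
\angle(\sigma,\tau)=\inf\Big\{\frac1L\Big(1+\sup_{|w|\le L}d(\sigma(w),\tau(Ow))\Big):\ 0<L\le S,\ O\in\mathrm O(m)\Big\}.
\]
This quantity is symmetric; we will not need a triangle inequality. If $\tau$ is an $a$-neighbour of $\sigma$, then
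\begin{equation}\label{nb}
\angle(\sigma,\tau)\le(a+3)/(S-a).
\end{equation}
A real function $\phi$ is \emph{$\Lambda$-tame} on a set of discs if $|\phi(\sigma)-\phi(\tau)|\le\Lambda\angle(\sigma,\tau)$ on that set. Maxima and minima of $\Lambda$-tame functions are $\Lambda$-tame.

To construct tame functions we view a disc from $u$. For $1\le L\le S$ and $|w|\le1$ put
\[\sigma^{u,L}(w)=[u,\sigma(Sw)]_{L/S}.\]
By \eqref{conv} and \eqref{disc},
\begin{equation}\label{cone}
d(\sigma^{u,L}(w),\sigma(Lw))\le d(u,\sigma(0))+1.
\end{equation}

\begin{lemma}\label{view}
Let $\sigma,\tau\in\Omega(u,W)$ and $\theta>\angle(\sigma,\tau)$. There is $O\in\mathrm O(m)$ such that, for all $L\in[1,S]$ and $w,w'\in B^m(1)$,
\[d\big(\sigma^{u,L}(w),\tau^{u,L}(Ow')\big)\le C(W,L)\,(\theta+|w-w'|).\]
\end{lemma}
\begin{proof}
Choose $L'$ and $O$ giving a value less than $\theta$ in the definition of $\angle(\sigma,\tau)$. Then $1/L'\le\theta$. If $L\le L'$, then by \eqref{conv} and \eqref{cone} the distance is at most
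\[\frac L{L'}\,d\big(\sigma^{u,L'}(w),\tau^{u,L'}(Ow')\big)\le\frac L{L'}\big(2W+3+L'|w-w'|+\theta L'\big).\]
If $L>L'$, then $\theta\ge1/L$, and both points lie in $B(u,L+W+1)$. The claim follows in both cases.
\end{proof}

The next lemma says that the space of directions is finite-dimensional.

\begin{lemma}\label{pou}
There is $n=n(X,m)$ with the following property. For all $\theta,W>0$ there are $Q,\Lambda$ such that for each $u\in V$ there are at most $Q$ functions $\psi_j\colon\Omega\to[0,1]$ satisfying:
\begin{enumerate}
\item each $\psi_j$ is $\Lambda$-tame on $\Omega(u,W)$ and is not identically zero on $\Omega_u$;
\item at each $\sigma\in\Omega_u$ they sum to $1$, and at most $n$ of them are nonzero;
\item if $\sigma,\tau\in\Omega_u$ and $\psi_j(\sigma)\psi_j(\tau)>0$, then $\angle(\sigma,\tau)\le\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $dw$ be the invariant probability measure on the unit sphere of $\R^m$. The number $c=-\frac12\int\langle w,z\rangle|z-w|\,dw$ does not depend on the unit vector $z$. It is positive, as one sees by pairing $w$ with $-w$. Fix $L_1\ge1$ with $(2cL_1-6)/(L_1+3)\ge c$.

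List $V\cap B(u,L_1+3)$ as $v_1,\dots,v_q$. Here $q$ is bounded in terms of $X$ and $m$. For $\sigma\in\Omega$ define
\[
p_i(\sigma)=\frac1{L_1+3}\int w\,\Big(d\big(u,\sigma^{u,L_1}(w)\big)-d\big(v_i,\sigma^{u,L_1}(w)\big)\Big)\,dw\ \in B^m(1).
\]
Let $\sigma\in\Omega_u$ and $|z|=1$. Some $v_i$ lies within $1$ of $\sigma(L_1z)$. For this $i$, the difference of distances in the integrand is within $6$ of $L_1-L_1|z-w|$. Hence $\langle p_i(\sigma),z\rangle\ge c$. Since $z$ was arbitrary,
\begin{equation}\label{span}
B^m(c)\subset\operatorname{conv}\{p_1(\sigma),\dots,p_q(\sigma)\}\qquad(\sigma\in\Omega_u).
\end{equation}

Let $L_2$ be large in terms of $\theta$. Put
\[\Theta_i(\sigma)=\sigma^{u,L_2}(p_i(\sigma)),\qquad\psi_{\mathbf y}(\sigma)=\prod_{i=1}^q\xi_{y_i}(\Theta_i(\sigma))^2\quad(\mathbf y\in V^q).\]
Keep only those $\psi_{\mathbf y}$ that do not vanish identically on $\Omega_u$. Their number is bounded, since $\Theta_i(\Omega_u)\subset B(u,L_2+2)$. Assertion (2) holds with any $n\ge N^q$.

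For (1), let $\sigma,\tau\in\Omega(u,W)$ and $\theta'>\angle(\sigma,\tau)$, and take $O$ from Lemma~\ref{view}. Substituting $Ow$ for $w$ in the integral for $p_i(\tau)$ gives $|p_i(\tau)-Op_i(\sigma)|\le C\theta'$. The same lemma, with $L=L_2$, then gives $d(\Theta_i\sigma,\Theta_i\tau)\le C'\theta'$. Here $C,C'$ depend only on $W,L_1,L_2$. Now (1) follows from \eqref{xi}.

Under the hypothesis of (3) we have $d(\Theta_i\sigma,\Theta_i\tau)\le4$. By \eqref{cone},
\[d\big(\sigma(L_2p_i(\sigma)),\tau(L_2p_i(\tau))\big)\le8\qquad(0\le i\le q),\]
where we put $p_0=0$. So corresponding distances in the families $(p_i(\sigma))$ and $(p_i(\tau))$ differ by at most $18/L_2$. By Lemma~\ref{euc}, there is $O\in\mathrm O(m)$ with $|Op_i(\sigma)-p_i(\tau)|=o(1)$, uniformly as $L_2\to\infty$. Thus $d(\sigma(w),\tau(Ow))=o(L_2)$ at the points $w=L_2p_i(\sigma)$. By \eqref{span} and at most $q$ applications of \eqref{qc}, the same holds on $B^m(cL_2)$. Hence $\angle(\sigma,\tau)\le\theta$ for large $L_2$.
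\end{proof}

\subsection{General position}

\begin{lemma}\label{gp}
For all $M,W,\Lambda$ there are $\delta>0$ and $\Lambda'$ with the following property. Let $i\mapsto u_i$ be an at most $M$-to-one map from a set $I$ to $V$. Let $\phi_i\colon\Omega\to[-1,1]$ be $\Lambda$-tame on $\Omega(u_i,W+2)$. Then there are functions $\phi_i'\colon\Omega\to\R$, which are $\Lambda'$-tame on $\Omega(u_i,W+2)$, such that $|\phi_i'-\phi_i|\le\frac12$ and
\[\#\{i:\ d(u_i,\sigma(0))\le W,\ |\phi_i'(\sigma)|\le\delta\}<n\qquad\text{for every }\sigma\in\Omega.\]
\end{lemma}
\begin{proof}
Put $I_u=\{i:d(u_i,u)\le W+1\}$. Its cardinality is bounded, and for $i\in I_u$,
\[\Omega_u\subset\Omega(u_i,W+2)\subset\Omega(u,2W+3).\]
Call the family \emph{$\delta$-generic at $u$} if, for each $\sigma\in\Omega_u$, fewer than $n$ indices $i\in I_u$ satisfy $|\phi_i(\sigma)|\le\delta$. It suffices to achieve this at every $u$.

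\emph{Local step.} Suppose that the $\phi_i$ are bounded by $2$ and $\Lambda$-tame on the sets $\Omega(u_i,W+2)$, and let $\gamma>0$. We change the functions with $i\in I_u$ by at most $2\gamma$ so that the family becomes $\delta_*$-generic at $u$. The number $\delta_*>0$ and the new tameness constant will depend only on $M,W,\Lambda,\gamma$.

Apply Lemma~\ref{pou} with the parameters $(\gamma/\Lambda,2W+3)$. Choose $\sigma_j\in\Omega_u$ with $\psi_j(\sigma_j)>0$, and put
\[\bar\phi_i=\sum_j\phi_i(\sigma_j)\,\psi_j\qquad(i\in I_u).\]
These functions are tame on $\Omega(u,2W+3)$ with a controlled constant, and $|\bar\phi_i-\phi_i|\le\gamma$ on $\Omega_u$.

Let $I'\subset I_u$ have $n$ elements. Any $n$ points of $\R^{I'}$ lie in an affine hyperplane. So $(\bar\phi_i)_{i\in I'}$ maps $\Omega_u$ into a union of at most $Q^n$ hyperplanes. Choose $(t_i)$ uniformly in $[0,\gamma]^{I_u}$. The probability that $(t_i)_{i\in I'}$ lies within sup-distance $\delta_*$ of a given hyperplane is at most $2n\delta_*/\gamma$. For small $\delta_*$, a union bound gives a choice of $(t_i)$ avoiding all these events for all $I'$.

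Replace $\phi_i$ by the median of $\phi_i-2\gamma$, $\bar\phi_i-t_i$ and $\phi_i+2\gamma$. The new function equals $\bar\phi_i-t_i$ on $\Omega_u$, so the new family has the required properties.

\emph{Global step.} By bounded geometry, we can colour $V$ with a bounded number of colours so that distinct points of the same colour are more than $2W+2$ apart. The sets $I_u$ belonging to one colour are then disjoint. Put $\delta_0=\frac12$. In round $s=1,2,\dots$, perform the local step with $\gamma=\delta_{s-1}/4$ at all points of colour $s$. Let $\delta_s$ be the minimum of $\delta_{s-1}/2$ and the resulting $\delta_*$.

Round $s$ changes each function by at most $\delta_{s-1}/2$. So afterwards the family is $\delta_s$-generic at all points of colour at most $s$. The total change is at most $\frac12$, and the number of rounds is bounded.
\end{proof}

\subsection{Proof of Proposition~\ref{P2}}
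Fix $a\ge1$ and put $L=250a^2$.

\emph{Step 1: candidate markers.} For each $u\in V$ choose discs $\sigma_i\in\Omega_u$, at most $M=M(L)$ in number, such that each disc in $\Omega_u$ is within distance $6$ of one of them on $B^m(L)$. To do this, fix a finite $1$-dense subset of $B^m(L)$. For each disc, record points of $V$ nearest to its values on this subset, and choose one disc for each record that occurs. Write $u_i=u$ for the chosen discs, and let $I$ be the set of all indices as $u$ varies.

Define
\[r_i(\sigma)=\inf_{O\in\mathrm O(m)}\ \sup_{|w|\le1}d\big(\sigma_i^{u_i,L}(w),\sigma^{u_i,L}(Ow)\big).\]
By Lemma~\ref{view}, for every $W$ this function is tame on $\Omega(u_i,W)$, with a constant depending only on $W$ and $L$. By \eqref{cone}, every $\sigma\in\Omega_u$ has $r_i(\sigma)\le10$ for some $i$ with $u_i=u$.

Say that $i$ \emph{covers} a point $x$ if $d(x,\sigma_i(w))\le5$ for some $|w|\le a$. In that case $d(x,u_i)\le a+7$. Colour $I$ with colours $1,\dots,J$, where $J=J(a)$, so that distinct indices with $d(u_i,u_j)\le a+7$ have different colours. Put $W=(J+2)(a+7)$.

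Apply Lemma~\ref{gp} to the functions $r_i-11$, truncated to $[-1,1]$. We obtain $\phi_i'$, $\delta$ and $\Lambda'$. Take $S$ so large that in addition $S\ge L+a$ and
\begin{equation}\label{Slarge}
\Lambda'(a+3)/(S-a)<\delta.
\end{equation}
Call $i$ \emph{active} for $\sigma$ if $\phi_i'(\sigma)<0$. Then
\[r_i(\sigma)\le10\ \Longrightarrow\ i\text{ is active for }\sigma\ \Longrightarrow\ r_i(\sigma)<12.\]

\emph{Step 2: selection.} By induction on the colour, call $i$ \emph{selected} for $\sigma$ if it is active for $\sigma$ and $u_i$ is not covered by a selected index of smaller colour. This rule has two immediate properties.
\begin{itemize}
\item[(a)] Whether $i$ is selected depends only on which indices $j$ with $d(u_i,u_j)\le(J-1)(a+7)$ are active.
\item[(b)] If $i\ne j$ are selected for the same disc, it cannot happen that $i$ covers $u_j$ and $j$ covers $u_i$.
\end{itemize}
Given $\sigma$, choose $u$ with $\sigma\in\Omega_u$. Some active index has base point $u$. Either it is selected, in which case it covers $u$ itself, or a selected index of smaller colour covers $u$. Let $i(\sigma)$ be a selected index covering $u$, and put $\chi(\sigma)=u_{i(\sigma)}$. Then $d(\chi(\sigma),\sigma(0))\le a+8$.

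\emph{Step 3: boundedly many types.} Fix $\sigma\in\Omega$, and let $\tau$ range over its $a$-neighbours. We have $d(\tau(0),\sigma(0))\le a+2$, and so $d(u_{i(\tau)},\sigma(0))\le2(a+7)$. Put
\[I(\sigma)=\{j:d(u_j,\sigma(0))\le(J+1)(a+7)\}.\]
For $j\in I(\sigma)$, both $\sigma$ and $\tau$ lie in $\Omega(u_j,W)$. By \eqref{nb} and \eqref{Slarge}, $|\phi_j'(\tau)-\phi_j'(\sigma)|<\delta$. So the activity of $j$ can depend on $\tau$ only if $|\phi'_j(\sigma)|\le\delta$, and this holds for fewer than $n$ indices in $I(\sigma)$.

The neighbours therefore fall into at most $2^n$ \emph{types}, according to which indices of $I(\sigma)$ are active. Fix a type, and let $I_*$ be the set of indices $i(\tau)$ with $\tau$ of that type. By (a), all members of $I_*$ are selected for every disc of that type. It remains to bound $|I_*|$ independently of $a$.

\emph{Step 4: counting one type.} Let $i=i(\tau)\in I_*$. Since $r_i(\tau)<12$, inequality \eqref{cone} shows that, after an orthogonal change of parameter, $\sigma_i$ is within $a+23$ of $\tau$ on $B^m(L)$. As $\tau$ is an $a$-neighbour of $\sigma$, there is $O_i\in\mathrm O(m)$ with
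\[d(\sigma_i(O_iw),\sigma(w))\le2a+25\qquad(|w|\le L).\]
Since $i$ covers a point within $1$ of $\tau(0)$, there are also $w_i,e_i\in B^m(a)$ with $d(\sigma_i(O_iw_i),\sigma(e_i))\le7$. Put
\[z_i=e_i-w_i\in B^m(2a),\qquad\hat\sigma_i(z)=\sigma_i(O_i(z-z_i)).\]
Then
\[d(\hat\sigma_i(z_i),u_i)\le1,\qquad d(\hat\sigma_i(e_i),\sigma(e_i))\le7,\qquad d(\hat\sigma_i,\sigma)\le30a\ \text{ on }B^m(L-2a).\]

Let $F$ be the pointwise distance between any two of the maps $\sigma$ and $\hat\sigma_i$, $i\in I_*$. Then $F\le60a$ on $B^m(L-2a)$. Given distinct $z,z'\in B^m(2a)$, extend the segment from $z$ through $z'$ to length $L-4a$. By \eqref{qc},
\begin{equation}\label{par}
F(z')\le F(z)+\frac{4a}{L-4a}\cdot60a+2\le F(z)+3.
\end{equation}
In particular $d(\hat\sigma_i(0),\sigma(0))\le10$ for all $i\in I_*$.

Suppose that distinct $i,j\in I_*$ satisfy $d(\hat\sigma_i(0),\hat\sigma_j(0))\le1$ and $|z_i-z_j|\le a$. By \eqref{par}, $d(\hat\sigma_i(z_j),\hat\sigma_j(z_j))\le4$. Hence $d(\sigma_i(O_i(z_j-z_i)),u_j)\le5$, so $i$ covers $u_j$. By symmetry $j$ covers $u_i$, contradicting (b).

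The points $(\hat\sigma_i(0),z_i/a)$, $i\in I_*$, are therefore $1$-separated in $B(\sigma(0),10)\times B^m(2)$ with the maximum metric. By bounded geometry, their number is at most some $n'=n'(X,m)$. Thus $\chi$ takes at most $2^nn'$ values on the $a$-neighbours of $\sigma$. Neither $n$ nor $n'$ depends on $a$. This proves Proposition~\ref{P2}, and with it Theorem~\ref{B}.\qed

\end{document}
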